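\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\mv}{\mathrm{mv}}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
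\DeclareMathOperator{\rad}{rad}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\title[Complete sheaves and partial desingularization]{Moduli of complete sheaves, spectral sequences, and partial desingularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complete sheaf is a polystable sheaf $F$ with a multiplicative spectral sequence from $\End(F)$ to $\Ext^1(F,F)$ which has polystable differentials and in which only the scalar endomorphisms survive. We show that complete sheaves on any projective scheme form a proper Deligne--Mumford stack, and that this stack is Kirwan's partial desingularization of the moduli space of semistable sheaves. This gives a modular orbifold desingularization with normal crossing boundary, in every rank, for 1) vector bundles on curves, 2) sheaves on del Pezzo surfaces, and 3) quiver representations. On K3 and abelian surfaces we prove that the closure of the stable locus is smooth for every Mukai vector, and we determine its points. We also obtain a form of Langton's theorem in which the limit is unique.
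\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $X$ is a complex projective scheme with a very ample line bundle, and $P$ is a fixed Hilbert polynomial.

Our goal is to determine what the partial desingularization of a moduli space of semistable sheaves parametrizes. Three stacks are involved.

\begin{itemize}
\item The stack $\fM$ parametrizes semistable sheaves on $X$ with Hilbert polynomial $P$. Its moduli space is $\bM$.
\item The stack $\fK$ is the partial desingularization of $\fM$. It is produced by an algorithm of blow ups and deletions, due to Kirwan \cite{Kir85} when $\fM$ is smooth and to Kiem, Li and Savvas \cite{KLS17} in general.
\item The stack $\fC$ parametrizes the following objects.
\end{itemize}

\begin{defi}\label{def:complete}
A \emph{complete sheaf} $(F;d_1,\dots,d_k)$, $k\ge 0$, consists of a polystable sheaf $F$ and nonzero derivations $d_i:A_i\to N_i$, each given up to a scalar, where
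\[
 A_1=\End(F),\quad N_1=\Ext^1(F,F),\quad A_{i+1}=\ker d_i,\quad N_{i+1}=\coker d_i.
\]
We require that $A_{k+1}=\CC$ and that each $d_i$ is \emph{polystable}. The latter means that $d_i(a)=av_i-v_ia$ for some $v_i\in N_i$ whose orbit under conjugation by $A_i^{\times}$ is closed.
\end{defi}

The complete sheaves with $k=0$ are the stable sheaves. The others arise as follows. When stable sheaves degenerate to $F$, a non-scalar endomorphism of $F$ extends along the family only to a finite order. The first obstruction is a derivation $d_1$. The endomorphisms in its kernel extend further until they meet a second obstruction $d_2$, and so on. Families of complete sheaves over an arbitrary base are defined in Section \ref{sec:families}. The definition refers neither to a quotient presentation of $\fM$ nor to a blow up of it.

\subsection{Main results}

In the following statements the scalar automorphisms of sheaves are removed by rigidification.

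\begin{theo}[Theorem \ref{thm:main}]\label{thm:mainintro}
The stack $\fC$ of complete sheaves is isomorphic to $\fK$. It is a proper Deligne--Mumford stack with abelian stabilizers and projective coarse moduli space, and $\fC\to\fM$ is an isomorphism over the stable locus.
\end{theo}

\begin{theo}[Theorem \ref{thm:smooth}]\label{thm:smoothintro}
If $\fM$ is smooth, then $\fC$ is smooth and the complement of the stable locus is a simple normal crossing divisor. This applies to vector bundles of any rank and degree on a smooth curve, and to sheaves of positive dimension on a del Pezzo surface.
\end{theo}

The same proofs apply to representations of quivers. On a Calabi--Yau threefold, the generalized Donaldson--Thomas invariant of \cite{KLS17} is the degree of a virtual cycle on $\fK$. By Theorem \ref{thm:mainintro}, it is a virtual count of complete sheaves.

On a K3 or abelian surface, $\fM$ is in general singular, and Serre duality gives a symplectic form $\omega$ on $\Ext^1(F,F)$. We call a complete sheaf \emph{symplectic} if the kernel of $N_1\to N_{k+1}$ is isotropic and $\omega(ax_i-x_ia,x_i)=0$ for all $i$ and all $a\in A_i$. Here $x_i\in N_1$ is a lift of $v_i$, and by isotropy the choice does not matter.

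\begin{theo}[Theorem \ref{thm:K3}]\label{thm:K3intro}
Let $X$ be a K3 or abelian surface, with any polarization and any $P$. The closure of the stable locus in $\fC$ is a smooth proper Deligne--Mumford stack with simple normal crossing boundary. Its closed points are the symplectic complete sheaves.
\end{theo}

Thus we have a diagram
\[
 \xymatrix{\fC\ar[rd]\ar[rr]^{\cong}&&\fK\ar[ld]\\&\bM,}
\]
in which the left arrow forgets the derivations and the right arrow is induced by blow ups. Smoothness in Theorems \ref{thm:smoothintro} and \ref{thm:K3intro} is smoothness of stacks. The coarse spaces may have abelian quotient singularities.

\subsection{Modular desingularizations}

The problem of resolving $\bM$ by another moduli space goes back to Seshadri \cite{Ses77} and to Narasimhan and Ramanan \cite{NR78}, who solved it for bundles of rank two on a curve. Seshadri's method uses the variety of degenerations of the algebra of $r\times r$ matrices. Le Bruyn and Reichstein showed that this variety is singular for all $r\ge3$ (\cite{LBR99}).

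Kirwan's algorithm works in every rank (\cite{Kir86}), and it has been extended to stacks with good moduli spaces (\cite{ER21,Sav20,HRS22}). Its output has been compared with other moduli spaces when a semistable sheaf has at most two stable factors. For rank two bundles see \cite{KL04,Kie07}. Chung and Moon \cite{CM16} identified the partial desingularization of a space of $2\times2$ Kronecker modules with a space of stable maps. O'Grady's resolution for K3 surfaces \cite{OG99} also concerns two stable factors. To our knowledge, no moduli problem for $\fK$ was known in arbitrary rank.

Several ingredients of our definition come from elsewhere. A sequence of linear maps, each from the kernel to the cokernel of the previous one, is a classical complete collineation. Kapranov and Routis \cite{KR17} view it as a spectral sequence. Thaddeus \cite{Tha99} describes it by a chain of graphs in a Grassmannian, and Hu and Li \cite{HL10} study the corresponding blow up for a perfect complex. The use of Koszul complexes of possibly vanishing sections follows Khan and Rydh \cite{KR18}, whose functor of points for a single derived blow up underlies \cite{HRS22}. The new point is that two conditions on a complete collineation, multiplicativity and polystability, reproduce the whole of Kirwan's algorithm, including its scheme structure.

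\subsection{Sheaves on a quadric surface}

Let $\bM_2$ be the moduli space of semistable sheaves of class $(2,2)$ and Euler characteristic $2$ on a smooth quadric. Chung and Moon constructed a resolution $\widetilde{\bM}_2\to\bM_2$ by three blow ups and asked for its modular meaning (\cite[Question 1.3]{CM16}). This question was our starting point. We show in Section \ref{ssec:quadric} that the first two blow ups give the coarse space of complete sheaves. The third resolves a $\mathbb{Z}/2$-quotient singularity, along which the stack $\fC$ is already smooth.

\subsection{Stable reduction}

By Langton's theorem \cite{Lan75}, a stable sheaf over $\CC((z))$ has a semistable limit, which is unique only up to $S$-equivalence. The stack $\fC$ selects one model, and this model has an elementary characterization. Let $F$ be a flat family of semistable sheaves over $\CC[[z]]$. We say that $F$ is \emph{polystable to all orders} if, for every $m\ge1$, every exact sequence
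\[
 0\to F'\to F/z^mF\to F''\to0
\]
splits whenever $F''$ is flat over $\CC[z]/z^m$ and has the same reduced Hilbert polynomial as $F$.

\begin{theo}[Theorem \ref{thm:langton}]\label{thm:langtonintro}
After adjoining a root of $z$, every geometrically stable sheaf over $\CC((z))$ has a model which is polystable to all orders. This model is unique up to multiplication by a scalar, and it is the model which extends to $\fC$.
\end{theo}

For quiver representations with all dimensions one, the analogous statement is the max-balancing theorem of Schneider and Schneider \cite{SS91}.

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:families} we define $\fC$ and express it in terms of matrices. Theorem \ref{thm:mainintro} is proved in Section \ref{sec:iso}. Sections \ref{sec:geometry}, \ref{sec:K3} and \ref{sec:langton} contain the proofs of Theorems \ref{thm:smoothintro}, \ref{thm:K3intro} and \ref{thm:langtonintro}.

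\subsection{Notation and conventions}

Moduli functors are defined on schemes of finite type over $\CC$. In the proofs we keep the scalar automorphisms; the words \emph{proper} and \emph{Deligne--Mumford} always refer to the rigidification. We write $[a,v]=av-va$. For a representation $N$ of a connected reductive group $H$, the \emph{moving part} $N^{\mv}=\fh N$ is the sum of the nontrivial irreducible summands, and $N_H=N/N^{\mv}$. Both are exact functors of $N$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quiver representations and derivations}\label{ssec:quiver}

Let $A=\prod\End(V_\alpha)$ be a semisimple algebra. A finite dimensional $A$-bimodule $N$ is a direct sum of spaces $\Hom(V_\alpha,V_\beta)$, so it is the space of representations of a quiver on $V=\bigoplus V_\alpha$. Every derivation from $A$ to a bimodule is inner. Hence $v\mapsto d=[\,\cdot\,,v]$ is an $A^\times$-equivariant bijection from $N^{\mv}$ to the space of derivations $A\to N$.

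The orbit of $v$ is closed if and only if $v$ is a semisimple representation (\cite{Kin94}). So $d$ is polystable if and only if the following holds:
\begin{equation}\label{eq:criterion}
 \begin{gathered}
 \text{for each idempotent $e\in A$ with $(1-e)ve=0$,}\\
 \text{there is an idempotent $e'\in\ker d$ with $e'A=eA$.}
 \end{gathered}
\end{equation}
In this case $\ker d=\End(v)$ is semisimple, and $\coker d$ is a bimodule over it. Thus all algebras $A_i$ in Definition \ref{def:complete} are semisimple. We put $H_i=A_i^\times$, a connected reductive group.

From now on we fix a semisimple algebra $A_0$ and a bimodule $R$, and we put $G=A_0^\times$ and $n=\dim A_0$. We also fix a stability condition in the sense of King \cite{Kin94}, with loci $R^s\subset R^{ss}\subset R$. For $x\in R$, the spaces $\End(x)$ and $\Ext^1(x,x)$ are the kernel and the cokernel of $[\,\cdot\,,x]:A_0\to R$. \emph{Complete representations} are defined as in Definition \ref{def:complete}.

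\subsection{Moduli space of semistable sheaves}\label{ssec:ACK}

For $n_1\gg n_0\gg0$, let $\Phi(F)$ be the Kronecker module
\[
 H^0(F(n_0))\otimes H^0(\cO_X(n_1-n_0))\longrightarrow H^0(F(n_1)),
\]
and let $R$ be the space of Kronecker modules of this dimension vector. \'Alvarez-C\'onsul and King \cite[\S\S3--6]{ACK07} proved the following. The functor $\Phi$ is fully faithful on flat families of semistable sheaves with Hilbert polynomial $P$. It identifies $\fM$ with $[Z/G]$ for a locally closed subscheme $Z\subset R^{ss}$, and $\Phi(\mathrm{gr}\,F)\cong\mathrm{gr}\,\Phi(F)$.

In fact $Z$ is closed in $R^{ss}$. Since $\bM$ is proper, the image of $Z$ in $R^{ss}\git G$ is closed. So every closed orbit in the closure $\overline Z\subset R^{ss}$ is the orbit of some $\Phi(\mathrm{gr}\,F)$. The closed invariant set $\overline Z\setminus Z$ therefore contains no closed orbit, and it is empty.

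\subsection{Partial desingularization}\label{ssec:Kirwan}

Kirwan's algorithm produces smooth $G$-varieties
\[
 \tR=Y_2\to Y_3\to\cdots\to Y_{n+1}=R^{ss}
\]
such that all stabilizers on $Y_{j+1}$ have dimension at most $j$. We use the following facts (\cite{Kir85,Rei89}; see also \cite[Theorem 2.11]{ER21} and \cite[\S2.1]{KLS17}).

\begin{enumerate}
\item[(K1)] The locus $\Delta_j\subset Y_{j+1}$ of points with $j$-dimensional stabilizer is smooth and closed, and it consists of closed orbits. Let $q\in\Delta_j$ and let $H=G_q^0$ be the identity component of its stabilizer. The normal space to $\Delta_j$ at $q$ is the $H$-moving part $\nu$ of $T_qY_{j+1}/\fg q$.
\item[(K2)] $Y_j$ is obtained from the blow up along $\Delta_j$ by deleting the strict transform of the set of points whose orbit closure meets $\Delta_j$. Its fiber over $q$ is $\PP(\nu)^{ss}$. A point $[v]$ of this fiber has closed $G$-orbit if and only if $Hv$ is closed in $\nu$, and $G_{[v]}^0=H_v^0$.
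\item[(K3)] $G/\Gm$ acts properly on $\tR$, and the quotient is projective over $R^{ss}\git G$.
\end{enumerate}

If $R^s$ is empty, so is $\tR$. By (K1) and (K2), each map $Y_j\to Y_{j+1}$ sends closed orbits to closed orbits. It is an isomorphism near any closed orbit outside $\Delta_j$, and such an orbit stays closed. Let $E_j$ be the pull-back to $\tR$ of the exceptional divisor of $Y_j$.

Now let $Z\subset R^{ss}$ be an invariant closed subscheme. Kiem, Li and Savvas \cite[\S2]{KLS17} define invariant closed subschemes $Z_j\subset Y_j$, starting with $Z_{n+1}=Z$. Away from the exceptional divisor, $Z_j$ agrees with $Z_{j+1}$. Let $\Sigma$ be an affine \'etale slice at $q\in\Delta_j$, and let $I_\Sigma$ be the ideal of $Z_{j+1}\cap\Sigma$. On the blow up of $\Sigma$, the ideal of $Z_j$ is
\begin{equation}\label{eq:intrinsic}
 \bigl(I_\Sigma,\ s^{-1}I_\Sigma^{\mv}\bigr),
\end{equation}
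where $s$ is a local equation of the exceptional divisor. The stack $\fK=[Z_2/G]$ depends only on $[Z/G]$, and it is Kirwan's partial desingularization when $Z$ is smooth (\cite{KLS17,Sav20}).

\section{Moduli stack of complete sheaves}\label{sec:families}

\subsection{Endomorphisms along a divisor}

A \emph{generalized divisor} on a scheme $S$ is a map $\sigma:L\to\cO_S$ from a line bundle; it is allowed to be zero. Let $K_\sigma=[L\to\cO_S]$ be its Koszul algebra, in degrees $-1$ and $0$. To lighten the notation we work locally, with $S=\Spec B$ and all line bundles trivialized.

For a flat family $F$ on $X\times S$ and a finitely generated $B$-module $M$, put
\[
 \cE_\sigma(F;M)=\Hom_{D(X\times S)}(F,F\otimes K_\sigma\otimes M),\qquad \cE_\sigma(F)=\cE_\sigma(F;B).
\]
Composition and the product of $K_\sigma$ make $\cE_\sigma(F)$ a $B$-algebra. If $\sigma$ is a nonzerodivisor, it is $\End(F/\sigma F)$. If $\sigma=0$, it is the square-zero extension $\End(F)\oplus\Ext^1(F,F)$. In general there is an exact sequence
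\begin{multline}\label{eq:les}
 \Hom(F,F\otimes M)\xrightarrow{\sigma}\Hom(F,F\otimes M)\to\cE_\sigma(F;M)\\
 \to\Ext^1(F,F\otimes M)\xrightarrow{\sigma}\Ext^1(F,F\otimes M).
\end{multline}
For a second generalized divisor $t$, the chain maps $(t,1):K_{\sigma t}\to K_\sigma$ and $(1,t):K_\sigma\to K_{\sigma t}$ induce
\[
 r:\cE_{\sigma t}(F)\to\cE_\sigma(F),\qquad \iota:\cE_\sigma(F)\to\cE_{\sigma t}(F).
\]
For nonzerodivisors these are restriction and multiplication by $t$.

A submodule $\cB\subset\cE_\sigma(F)$ is \emph{coflat} if the functor
\[
 M\longmapsto\coker\bigl(\cB\otimes M\to\cE_\sigma(F;M)\bigr)
\]
preserves injections. This plays the role of the flatness of the quotient in a Quot scheme. The pull-back of $\cB$ to $S'=\Spec B'$ is the image of $\cB\otimes B'$ in $\cE_\sigma(F_{S'})$.

\subsection{Families}

For a complete sheaf, the \emph{graph} of $d_i$ is the subalgebra
\[
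 \{(a,\xi)\in A_i\oplus N_1:\ \xi\text{ maps to }d_i(a)\in N_i\}\ \subset\ \cE_0(F).
\]
The length $k$ varies in a family, so we label $d_i$ by the number $\dim A_i$. Let $n$ be an upper bound for $\dim\End(F)$ on $\fM$.

\begin{defi}\label{def:family}
A \emph{family of complete sheaves} over $S$ consists of a family $F\in\fM(S)$, generalized divisors $t_2,\dots,t_n$, and coflat quasi-coherent subalgebras
\[
 \cB_j\subset\cE_{\tau_j}(F),\qquad \tau_j=t_jt_{j+1}\cdots t_n,\qquad 2\le j\le n,
\]
with the following properties.
\begin{enumerate}
\item[(C1)] $r(\cB_j)\subset\cB_{j+1}$ and $\iota(\cB_{j+1})\subset\cB_j$ for $j<n$.
\item[(C2)] For each closed point $p\in S$ there is a complete sheaf $(F_p;d_1,\dots,d_k)$ such that $t_j(p)=0$ exactly for $j=\dim A_1,\dots,\dim A_k$, and the pull-back of $\cB_{\dim A_i}$ to $p$ is the graph of a representative of $d_i$.
\end{enumerate}
We denote the stack of such families by $\fC$.
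\end{defi}

If $t_j$ is invertible, then (C1) determines $\cB_j$ from $\cB_{j+1}$. So $\fC$ does not depend on $n$. Over $\Spec\CC$, rescaling the lines on which the $t_j$ vanish rescales the $d_i$ independently. Hence the $\CC$-points of $\fC$ are the complete sheaves. Coflatness is local and is preserved by pull-back, as the proof of Proposition \ref{prop:dictionary} will show.

\subsection{Families in terms of matrices}\label{ssec:matrices}

Take $A_0$, $R$ and $n=\dim A_0$ as in Section \ref{ssec:quiver}. Give $A_0\oplus R$ the product
\[
 (\varphi,\psi)(\varphi',\psi')=(\varphi\varphi',\varphi\psi'+\psi\varphi').
\]
For a family of representations $x\in R\otimes B$, the derived endomorphism algebra is $(A_0\oplus R[-1])\otimes B$ with differential $[\,\cdot\,,x]$. Tensoring with $K_\sigma$ gives
\begin{equation}\label{eq:cocycles}
 \cE_\sigma(x;M)=\frac{\{(\varphi,\psi)\in(A_0\oplus R)\otimes M:\ [\varphi,x]=\sigma\psi\}}{\{(\sigma\chi,[\chi,x]):\ \chi\in A_0\otimes M\}}.
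\end{equation}
The algebra structure is induced by the product above. Moreover $r(\varphi,\psi)=(\varphi,t\psi)$ and $\iota(\varphi,\psi)=(t\varphi,\psi)$.

Let $\cP$ be the stack whose $S$-points consist of $x\in R^{ss}(S)$, generalized divisors $t_2,\dots,t_n$, and subbundles $\Gamma_j\subset(A_0\oplus R)\otimes\cO_S$ such that
\begin{equation}\label{eq:chain}
 (\varphi,\psi)\in\Gamma_j\Rightarrow(\varphi,t_j\psi)\in\Gamma_{j+1},\qquad
 (\varphi,\psi)\in\Gamma_{j+1}\Rightarrow(t_j\varphi,\psi)\in\Gamma_j
\end{equation}
for $2\le j\le n$. Here $\Gamma_{n+1}=\{(\chi,[\chi,x])\}$, and globally the summand $R$ is twisted by the line bundle of $\tau_j$. The stack $\cP$ is projective over $R^{ss}\times[\Aff^1/\Gm]^{n-1}$, so it is algebraic with affine diagonal. By \eqref{eq:chain}, $\Gamma_j$ lies between the denominator and the numerator of \eqref{eq:cocycles} for $\sigma=\tau_j$. Thus it is the preimage of a submodule $\cB_j\subset\cE_{\tau_j}(x)$.

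Let $\cP^a\subset\cP$ be the closed substack on which all $\Gamma_j$ are subalgebras. Let $\cP^c\subset\cP^a$ be the subfunctor on which (C2) holds, with complete representations in place of complete sheaves.

Finally, let $Z\subset R^{ss}$ be an invariant closed subscheme, and let $I\subset\CC[R]$ be the ideal of its closure. For $x\in Z(B)$ put
\[
 T_x(M)=\{\psi\in R\otimes M:\ Dh_x(\psi)=0\text{ for all }h\in I\}.
\]
Let $\cP_Z\subset\cP$ be the closed substack on which $x$ lies in $Z$ and $\psi\in T_x(B)$ for all $(\varphi,\psi)\in\Gamma_j$ and all $j$. Put $\cP^c_Z=\cP^c\cap\cP_Z$.

\begin{prop}\label{prop:dictionary}
If $\fM=[Z/G]$ as in Section \ref{ssec:ACK}, then $\fC\cong[\cP_Z^c/G]$.
\end{prop}

\begin{proof}
Let $x\in Z(B)$ correspond to $F$. The groups $\Hom(F,F\otimes M)$ and $\Ext^1(F,F\otimes M)$ classify infinitesimal automorphisms and deformations over $\Spec(B\oplus M)$. So $\Phi$ identifies them with the kernel and the cokernel of $A_0\otimes M\to T_x(M)$. The derived functor of $\Phi$ commutes with tensoring by complexes of $B$-modules. It therefore gives maps $\cE_\sigma(F;M)\to\cE_\sigma(x;M)$ compatible with products, $r$, $\iota$ and \eqref{eq:les}. By a diagram chase in \eqref{eq:les}, these maps are injective, and their images are defined by the condition $\psi\in T_x(M)$.

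Next we treat coflatness. Put $D=(A_0\oplus R)\otimes B$. The conditions $[\varphi,x]=\sigma\psi$ and $\psi\in T_x(M)$ define the kernel of $D\otimes M\to D'\otimes M$, for a map $D\to D'$ of finite free modules. If $\Gamma\subset D$ is the preimage of $\cB\subset\cE_\sigma(F)$, then
\[
 \coker\bigl(\cB\otimes M\to\cE_\sigma(F;M)\bigr)=\ker\bigl((D/\Gamma)\otimes M\to D'\otimes M\bigr).
\]
For $M'\subset M$, the kernel of $(D/\Gamma)\otimes M'\to(D/\Gamma)\otimes M$ maps to zero in $D'\otimes M'$, because $D'$ is free. Hence $\cB$ is coflat if and only if $D/\Gamma$ is flat, that is, $\Gamma$ is a subbundle.

It remains to compare the two versions of (C2). A sheaf $F$ is polystable if and only if $x$ is. We have $\End(F)=\End(x)$, and $\Ext^1(F,F)$ is a subbimodule of $\Ext^1(x,x)$. A derivation with values in a subbimodule is inner in that subbimodule, so its polystability can be tested in either space. Hence complete sheaves correspond to the complete representations in $Z$ whose graphs lie in $\cE_0(F)$.
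\end{proof}

\section{Isomorphism between $\fC$ and $\fK$ via normal forms}\label{sec:iso}

We first show that $\cP^c\cong\tR$. The idea is to cover both sides by the same explicit charts.

\subsection{The charts}\label{ssec:charts}

Consider a complete representation $(x_0;d_1,\dots,d_k)$. Let $W_i\subset R$ be the space of elements commuting with $A_{i+1}$, so that $W_0\subset\dots\subset W_k=R$ and $x_0\in W_0$. Since $H_{i+1}$ is reductive, $v_i\in N_i$ lifts to some $x_i\in W_i$. We call $(x_0,\dots,x_k)$ a \emph{representing sequence}. Then
\[
 N_i=R/J_i,\qquad J_i=\sum_{0\le l<i}[A_l,x_l].
\]
The kernel of $[\,\cdot\,,x_l]:A_l\to R/J_l$ is $A_{l+1}$. Therefore, for every $i$, the map
\begin{equation}\label{eq:injective}
 \bigoplus_{l=0}^{i}A_l/A_{l+1}\longrightarrow R,\qquad (a_l)\longmapsto\sum[a_l,x_l]
\end{equation}
is injective. It is also $H_{i+1}$-equivariant.

Let $U=\Aff^k\times W_0\times\dots\times W_k$, with coordinates $(s_1,\dots,s_k,w_0,\dots,w_k)$ and base point $u=(0,x_0,\dots,x_k)$. Put $\sigma_0=1$, $\sigma_i=s_1\cdots s_i$, and
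\[
 y_k=w_k,\qquad y_i=w_i+s_{i+1}y_{i+1},\qquad x=y_0=\sum_{i=0}^k\sigma_iw_i.
\]
Since $A_i$ commutes with $w_0,\dots,w_{i-1}$, we have
\begin{equation}\label{eq:divisible}
 [a,x]=\sigma_i[a,y_i]\qquad(a\in A_i).
\end{equation}

\begin{lemm}\label{lem:standard}
Near $u$, the solutions of $[\varphi,x]=\sigma_i\psi$ form a subbundle $\Gamma_i^U$ of $(A_0\oplus R)\otimes\cO_U$. It is generated by the sections
\begin{equation}\label{eq:generators}
 (s_{l+1}\cdots s_i\,a,\ [a,y_l]),\qquad a\in A_l,\quad 0\le l\le i.
\end{equation}
For $i\ge1$, its fiber at $u$ is $\{(a,\psi): a\in A_i,\ \psi\equiv[a,x_i] \bmod J_i\}$, the preimage of the graph of $d_i$.
\end{lemm}

\begin{proof}
For each $l$, let $b$ run through a basis of a complement of $A_{l+1}$ in $A_l$. Together with $1$, these elements form a basis of $A_0$. By \eqref{eq:injective}, the sections $[b,y_l]$ are part of a frame of $R\otimes\cO_U$ near $u$. By \eqref{eq:divisible}, the map $[\,\cdot\,,x]$ is diagonal in these frames, with entries $\sigma_l$. The $s_l$ are nonzerodivisors, so the module of solutions has the basis
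\[
 (1,0),\qquad(s_{l+1}\cdots s_i\,b,[b,y_l])\ \text{ for }l<i,\qquad(b,[b,y_i])\ \text{ for }l\ge i.
\]
At $u$ these sections are independent and span the stated space.
\end{proof}

The \emph{standard family} near $u\in U$ is given by $x$, by $t_{\dim A_i}=s_i$ and $t_j=1$ for the other $j$, and by the bundles $\Gamma_i^U$. It is a point of $\cP^a$.

\subsection{The charts cover the partial desingularization}

\begin{prop}\label{prop:chart}
Near $u$, the map $x:U\to R$ lifts to a map $f:U\to\tR$, and $G\times U\to\tR$ is smooth at $(1,u)$. The divisor $f^*E_j$ is $\{s_i=0\}$ if $j=\dim A_i$ with $1\le i\le k$, and it is empty otherwise. Every closed point of $\tR$ is $f(u)$ for some representing sequence.
\end{prop}

\begin{proof}
Let $U_i=\Aff^i\times W_0\times\dots\times W_{i-1}\times R$, with last coordinate $y_i$ and base point $u_i=(0,x_0,\dots,x_i)$. The formula $y_i=w_i+s_{i+1}y_{i+1}$ defines dominant maps
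\[
 U=U_k\to\dots\to U_1\to U_0=R.
\]
The group $H_{i+1}$ acts on $U_i$ through the last coordinate. It fixes $u_i$, and $U_i\to R$ is equivariant.

Put $j=\dim A_{i+1}$ and $Y=Y_{j+1}$. We prove by induction on $i$ that $U_i\to R$ lifts near $u_i$ to a map $f_i:U_i\to Y$ with the following properties, where $q=f_i(u_i)$.
\begin{enumerate}
\item[(a)] $G\times U_i\to Y$ is smooth at $(1,u_i)$, and the exceptional divisors created so far pull back as stated.
\item[(b)] The orbit of $q$ is closed, and $G_q^0=H_{i+1}$.
\item[(c)] The derivative of $f_i$ in the last coordinate induces an isomorphism between the $H_{i+1}$-moving parts of $N_{i+1}$ and $T_qY/\fg q$.
\end{enumerate}
The lift is unique, so it is $H_{i+1}$-equivariant. For $i=0$ the claim holds because the blow ups with index greater than $\dim A_1$ do not affect the closed orbit of $x_0$. For $i=k$ we have $Y=\tR$, and the claim gives the first two assertions. Assume the claim for some $i<k$, and write $H=H_{i+1}$.

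\medskip
\textsf{Step 1.} The lift $f_{i+1}$ exists and satisfies (b).
\medskip

By (b), $q$ lies in the center $\Delta=\Delta_j$. By (c) and (K1), the normal space is $\nu=N_{i+1}^{\mv}$. The fixed locus $U_i^H=\Aff^i\times W_0\times\dots\times W_i$ maps to $\Delta$, and so does the divisor
\[
 \{s_{i+1}=0\}=U_i^H\times R\subset U_{i+1}.
\]
Hence the local equations of $\Delta$ become divisible by $s_{i+1}$ on $U_{i+1}$. On $\{u_i\}\times R$, the quotients are the components of the projection $R\to\nu$.

The image $v\in\nu$ of $x_{i+1}$ is nonzero, because $d_{i+1}\neq0$. So the ideal of $\Delta$ pulls back to $(s_{i+1})$ near $u_{i+1}$. We obtain a lift to the blow up, which sends $u_{i+1}$ to $q'=[v]$. The orbit $Hv$ is closed, and the stabilizer of $v$ is $H'=H_{i+2}$. By (K2), $q'$ lies in $Y_j$, its orbit is closed, and $G_{q'}^0=H'$. The following blow ups with index greater than $\dim A_{i+2}$ are isomorphisms near $q'$.

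\medskip
\textsf{Step 2.} The lift satisfies (a) and (c).
\medskip

The exceptional divisor $E$ pulls back to $\{s_{i+1}=0\}$. So for (a) it suffices to show that $G\times U_i^H\times R\to E$ is a submersion at the base point. The directions along the fiber $\PP(\nu)$ are reached because $R\to\nu$ is onto. The map $T_{u_i}U_i\to T_qY/\fg q$ is onto by induction. Taking $H$-invariants, we see that $T_{u_i}U_i^H\to T_q\Delta/\fg q$ is onto. This proves (a).

For (c), use the exact sequence
\[
 0\to\nu/(\CC v+\fh v)\to T_{q'}E/\fg q'\to T_q\Delta/\fg q\to0.
\]
The group $H'$ acts trivially on the last term and on the normal line $\CC v$ of $E$. Thus the $H'$-moving part of $T_{q'}Y_j/\fg q'$ equals that of $\nu/\fh v$. This equals the moving part of $N_{i+2}=N_{i+1}/\fh v$, and the identification is induced by the last coordinate. The induction is complete.

\medskip
\textsf{Step 3.} Every point is reached.
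\medskip

Take a closed point of $\tR$. Its orbit is closed, so its image in each $Y_j$ has closed orbit. Let $x_0$ be its image in $R$. The construction of $f_i$ uses only $x_0,\dots,x_i$. Suppose that these have been chosen so that $f_i(u_i)$ is the image of our point, and that $A_{i+1}\ne\CC$. By (K2), the image of our point in the next blow up is $[v]$ for some nonzero $v\in N_{i+1}^{\mv}$ with closed orbit. Let $x_{i+1}$ be a lift of $v$ fixed by the stabilizer of $v$. The dimensions of the algebras decrease, so the process ends with a representing sequence.
\end{proof}

On $\tR$, let $t_j$ be the inclusion $\cO(-E_j)\to\cO$, and let $\Gamma_j$ be the sheaf of all solutions of $[\varphi,x]=\tau_j\psi$. These sheaves are subalgebras and satisfy \eqref{eq:chain}. Their formation commutes with the flat base changes $G\times U\to\tR$. By Lemma \ref{lem:standard} and Proposition \ref{prop:chart}, they are subbundles and (C2) holds at every closed point. We obtain a $G$-equivariant morphism
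\[
 \Psi:\tR\longrightarrow\cP^c
\]
such that $\Psi\circ f$ is the standard family.

\subsection{The charts cover the moduli functor}

We use the following standard fact. Let $\Lambda$ be a finite algebra over a henselian local $\CC$-algebra, and let $A$ be a semisimple $\CC$-algebra. Then every homomorphism $A\to\Lambda/\rad\Lambda$ lifts to $\Lambda$, and any two lifts are conjugate under $1+\rad\Lambda$. Indeed, the matrix units $e^\alpha_{ab}$ of $A$ lift because idempotents do, and two lifts $\rho,\rho'$ are intertwined by $\sum_{\alpha,a}\rho'(e^\alpha_{a1})\rho(e^\alpha_{1a})$.

\begin{prop}\label{prop:normalform}
Let $B$ be a noetherian henselian local $\CC$-algebra with residue field $\CC$ and closed point $p$. Let $(x,t_j,\Gamma_j)\in\cP^a(B)$ satisfy (C2) at $p$. Then, after translation by an element of $G(B)$, it is the pull-back of a standard family under a map $\Spec B\to U$ sending $p$ to $u$.
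\end{prop}

\begin{proof}
Let $A_1\supset\dots\supset A_{k+1}$ be the algebras of the complete representation at $p$, and put $s_i=t_{\dim A_i}$. The other $t_j$ are units. We trivialize their line bundles so that they equal $1$; then $\Gamma_j=\Gamma_{j+1}$ for these $j$, by \eqref{eq:chain}. Write $\Gamma_{(0)}=\Gamma_{n+1}$ and $\Gamma_{(i)}=\Gamma_{\dim A_i}$ for $1\le i\le k$.

For $i\ge1$, the fiber of $\Gamma_{(i)}$ at $p$ is an extension of $A_i$ by the square-zero ideal $J_i$. Also $\Gamma_{(0)}\cong A_0\otimes B$. So for every $i\ge0$, the map $(\varphi,\psi)\mapsto\varphi(p)$ identifies $\Gamma_{(i)}/\rad\Gamma_{(i)}$ with $A_i$. Choose algebra sections $\rho_i:A_i\to\Gamma_{(i)}$.

The map $r:\Gamma_{(i)}\to\Gamma_{(i-1)}$ is an algebra homomorphism. Both $r\rho_i$ and $\rho_{i-1}|_{A_i}$ lift the inclusion $A_i\subset A_{i-1}$. After conjugating $\rho_{k-1},\dots,\rho_0$ in this order, we may assume that
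\[
 r\rho_i=\rho_{i-1}|_{A_i}\qquad(1\le i\le k).
\]
The first component of $\rho_0$ is conjugate to the inclusion $A_0\subset A_0\otimes B$ by some $g\in G(B)$ with $g(p)=1$. We translate the family so that it equals this inclusion. As $r$ preserves first components, we now have
\[
 \rho_i(a)=(a,\delta_i(a)),\qquad \delta_0=[\,\cdot\,,x],\qquad\delta_{i-1}|_{A_i}=s_i\delta_i,
\]
with derivations $\delta_i:A_i\to R\otimes B$.

Write $\delta_i=[\,\cdot\,,y_i]$, with $y_0=x$. Then $w_{i-1}:=y_{i-1}-s_iy_i$ commutes with $A_i$, so it lies in $W_{i-1}\otimes B$. Put $w_k=y_k$. The values $w_i(p)=y_i(p)$ form a representing sequence for the complete representation at $p$, and $(s_i,w_i)$ defines a map from $\Spec B$ to its chart. By \eqref{eq:chain}, $\Gamma_{(i)}$ contains $\iota^{i-l}\rho_l(a)$ for $a\in A_l$ and $l\le i$. These are the pull-backs of the generators \eqref{eq:generators}. Thus $\Gamma_{(i)}$ contains the pull-back of $\Gamma^U_i$. Both are subbundles with the same fiber at $p$, so they are equal.
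\end{proof}

\begin{theo}\label{thm:quiver}
The subfunctor $\cP^c$ is open in $\cP^a$, and $\Psi:\tR\to\cP^c$ is an isomorphism.
\end{theo}

\begin{proof}
Suppose that an $S$-point of $\cP^a$ satisfies (C2) at $p$. By Propositions \ref{prop:normalform} and \ref{prop:chart}, it lifts to $\tR$ over the henselization at $p$, and hence over an \'etale neighborhood of $p$. In particular (C2) holds near $p$. So $\cP^c$ is an open substack of $\cP^a$, and it has a smooth cover $T\to\cP^c$, with $T$ affine, which lifts to $\tR$.

The fiber product $T'=\tR\times_{\cP^c}T$ is affine over $\tR\times T$, so it is a separated scheme. The lift gives a section $T\to T'$, which is a closed immersion. Since $T'$ is smooth over $\tR$, it is reduced, and the locus where no $t_j$ vanishes is dense in it. Over this locus $\Psi$ is an isomorphism, both sides being $R^s$. Hence the section has dense image, and it is an isomorphism. By descent, so is $\Psi$.
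\end{proof}

\subsection{The equations of complete sheaves}

For $a\in A_0$ and $h\in\CC[R]$, put $(a\cdot h)(x)=Dh_x([a,x])$. Then $A_i\cdot I$ is the $H_i$-moving part of $I$. By \eqref{eq:divisible}, we have $Dh_x([a,y_i])=\sigma_i^{-1}(a\cdot h)(x)$ on $U$ for $a\in A_i$. We regard $\cP^c_Z$ as a closed subscheme of $\tR$. In view of \eqref{eq:generators}, its pull-back to $U$ has the ideal
\begin{equation}\label{eq:ideal}
 \bigl(I,\ \sigma_1^{-1}A_1\cdot I,\ \dots,\ \sigma_k^{-1}A_k\cdot I\bigr),
\end{equation}
where all functions are evaluated at $x$.

\begin{prop}\label{prop:KLS}
For every invariant closed subscheme $Z\subset R^{ss}$ we have $\cP^c_Z=Z_2$.
\end{prop}

\begin{proof}
We keep the notation of the proof of Proposition \ref{prop:chart}. We show by induction that, near $u_i$, the ideal of $f_i^{-1}(Z_{j+1})$ is generated by
\[
 \Theta=I+\sum_{1\le l\le i}\sigma_l^{-1}A_l\cdot I.
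\]
This is clear for $i=0$, and for $i=k$ it proves the proposition.

Assume it for $i<k$. Let $\Sigma$ be an \'etale slice at $q$, and let $\mathfrak{m}\subset A_0$ be an $H$-stable complement of $A_{i+1}$. The action map $((1+\mathfrak{m})\cap G)\times\Sigma\to Y$ is $H$-equivariant and \'etale at $(1,q)$. So on an $H$-equivariant \'etale neighborhood of $u_i$ we can write $f_i=g\cdot\beta$, where $g$ maps to $G$ and $\beta$ is an equivariant map to $\Sigma$. The subschemes $Z_{j+1}$ and $Z_j$ are $G$-invariant, so $g$ does not affect their pull-backs. Thus $\Theta'=\beta^*I_\Sigma$ generates the same ideal as $\Theta$. By \eqref{eq:intrinsic}, the pull-back of $Z_j$ to $U_{i+1}$ has the ideal
\[
 (\Theta',\ s_{i+1}^{-1}A_{i+1}\cdot\Theta').
\]

For $a\in A_{i+1}$ we have $[a,y_i]=s_{i+1}[a,y_{i+1}]$. So $s_{i+1}^{-1}a$ acts as a derivation from functions on $U_i$ to functions on $U_{i+1}$. By the Leibniz rule, we may replace $\Theta'$ by $\Theta$ in the last ideal. Since $A_{i+1}\cdot(A_l\cdot I)=A_{i+1}\cdot I$ for $l\le i$, this ideal is $(\Theta,\sigma_{i+1}^{-1}A_{i+1}\cdot I)$, as required.
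\end{proof}

\begin{theo}\label{thm:main}
There is an isomorphism $\fC\cong\fK$ over $\fM$. After rigidification, $\fC$ is a proper Deligne--Mumford stack with projective coarse moduli space, and the automorphism group of $(F;d_1,\dots,d_k)$ is a finite subgroup of $\Gm^k$. The map $\fC\to\fM$ is an isomorphism over the stable locus.
\end{theo}

\begin{proof}
The isomorphism follows from Propositions \ref{prop:dictionary} and \ref{prop:KLS}. The Kronecker quiver has no oriented cycles, so $R^{ss}\git G$ is projective. By (K3), the rigidification of the closed substack $[Z_2/G]\subset[\tR/G]$ is proper and Deligne--Mumford, with projective coarse space. Over the stable locus all $t_j$ are invertible and all $\cE_{\tau_j}(F)$ vanish, so there are no additional data.

An automorphism of a complete sheaf multiplies each $d_i$ by a scalar. This gives a homomorphism to $\Gm^k$. Let $g\in H_1$ lie in its kernel. If $g\in H_i$, then $g$ fixes the unique $v_i\in N_i^{\mv}$ inducing $d_i$, so $g\in H_{i+1}$. Hence $g\in H_{k+1}$ is a scalar.
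\end{proof}

\section{Geometry of $\fC$}\label{sec:geometry}

\subsection{Smoothness}

\begin{theo}\label{thm:smooth}
If $\fM$ is smooth, then $\fC$ is smooth, and the loci $\{t_j=0\}$ are smooth divisors meeting transversally. Their complement is the stable locus. The same holds for $[\cP^c_Z/G]$ whenever $Z$ is smooth.
\end{theo}

\begin{proof}
It suffices to show that the subscheme of $U$ defined by \eqref{eq:ideal} is smooth over $\Aff^k$ at $u$, if it contains $u$. Choose an $H_1$-stable subspace $\Theta\subset I$ which maps isomorphically to the conormal space of $Z$ at $x_0$. It generates $I$ near $x_0$. By the Leibniz rule we may replace $I$ by $\Theta$ in \eqref{eq:ideal}.

Put $\Theta_0=\Theta$ and $\Theta_m=A_m\cdot\Theta$ for $m\ge1$. Choose a basis adapted to the flag $\Theta_0\supset\dots\supset\Theta_{k+1}=0$. A basis element $h$ has \emph{level} $m$ if $h\in\Theta_m\setminus\Theta_{m+1}$. The ideal is generated by the functions $\sigma_m^{-1}h(x)$, one for each basis element.

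Restrict these functions to $s_1=\dots=s_k=0$. In level $0$ we get $h(w_0)$. In level $m\ge1$, write $h=\sum a\cdot h'$ with $a\in A_m$. Since $[a,w_0]=0$, we get
\[
 \sum Dh'_{w_0}([a,w_m])=Dh_{w_0}(w_m).
\]
So the Jacobian matrix with respect to $w_0,\dots,w_k$ is block triangular. Its $m$-th diagonal block consists of the linear forms $Dh_{x_0}|_{W_m}$ with $h$ of level $m$. These $h$ are independent in $\Theta/\Theta_{m+1}=\Theta_{H_{m+1}}$, which injects into $(R^*)_{H_{m+1}}=W_m^*$. Hence the Jacobian matrix has full rank.
\end{proof}

The stack $\fM$ is smooth when $\Ext^2(F,F)=0$ for all semistable $F$. This is automatic on a smooth curve. For sheaves of positive dimension on a del Pezzo surface, it follows from Serre duality and $\Hom(F,F\otimes\omega_X)=0$. This proves Theorem \ref{thm:smoothintro}.

\subsection{The quadric surface}\label{ssec:quadric}

We follow the notation of \cite{CM16}. Let $Q\subset\PP^3$ be a smooth quadric. Let $\bR$ be the moduli space of $2\times2$ matrices of linear forms on $\PP^3$, and let $\bK$ be the space of genus zero stable maps of degree $2$ to $Gr(2,4)$. By \cite[Theorems 1.1 and 1.2]{CM16}, $\bM_2$ is the blow up of $\bR$ at the two stable points with determinant $Q$, and $\bK$ is the partial desingularization of $\bR$. The resolution $\widetilde{\bM}_2$ is the blow up of $\bM_2\times_{\bR}\bK$ along the locus of double covers of lines.

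\begin{coro}
The coarse moduli space of complete sheaves over $\bM_2$ is $\bM_2\times_{\bR}\bK$.
\end{coro}

\begin{proof}
The two exceptional divisors of $\bM_2\to\bR$ consist of stable sheaves. Outside them, a matrix corresponds to the cokernel of its restriction $\cO_Q(-1,-1)^2\to\cO_Q^2$ (\cite[Proposition 3.8 and Theorem 5.7]{CM16}). The bundles $\cO_Q(-1,-1)$ and $\cO_Q$ form a strong exceptional pair, so this correspondence preserves homomorphisms and deformations. It is therefore an isomorphism between saturated open substacks containing all strictly semistable points. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{rema}
The fibers computed in \cite[\S6]{CM16} can be read off from Definition \ref{def:complete}. A strictly polystable sheaf is $\cO_C\oplus\cO_{C'}$ for two conics. If $C\ne C'$, then $d_1$ is a pair of nonzero classes in the two-dimensional spaces $\Ext^1(\cO_C,\cO_{C'})$ and $\Ext^1(\cO_{C'},\cO_C)$. The fiber is $\PP^1\times\PP^1$. If $C=C'$, then $v_1\in\CC^3\otimes\mathfrak{sl}_2$. Either its three components have no common eigenvector and $k=1$, or $v_1$ is conjugate to $\eta\otimes\mathrm{diag}(1,-1)$ and $d_2$ is a pair of nonzero vectors in $\CC^3/\CC\eta$. These are the open stratum and the exceptional divisor of the blow up of $\PP^5$ along the Veronese surface.
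\end{rema}

\section{Desingularization on K3 and abelian surfaces via moment maps}\label{sec:K3}

Let $X$ be a K3 or abelian surface, and let $\overline{\fC}\subset\fC$ be the closure of the stable locus.

\begin{theo}\label{thm:K3}
The stack $\overline{\fC}$ is smooth, and the loci $\{t_j=0\}$ are smooth divisors on it meeting transversally. A complete sheaf lies in $\overline{\fC}$ if and only if it is symplectic.
\end{theo}

We give the proof in Section \ref{ssec:moment}.

\subsection{Reduction to a quadratic model}

A morphism of stacks with good moduli spaces is \emph{strongly \'etale} if it is the base change of an \'etale map of the moduli spaces. Such a morphism preserves closed points, their automorphism groups and their tangent spaces.

\begin{lemm}\label{lem:local}
The closure of the stable locus in $[\cP_Z^c/G]$, with its divisors $t_j$ and its submodules $\cB_j$, can be constructed from the stack $[Z/G]$ alone. The construction commutes with strongly \'etale base change.
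\end{lemm}

\begin{proof}
Consider the submodule of \eqref{eq:cocycles} defined by $\psi\in T_x(M)$. It classifies deformations of $x$ in $[Z/G]$ over $\Spec(B\oplus M)$, together with a trivialization of their push-out along $\sigma:M\to M$. Hence this module, the maps $r$ and $\iota$, and coflatness depend only on the stack, and they are unchanged by \'etale morphisms. The same is then true of $[\cP_Z/G]$.

The closure of the stable locus in $\cP_Z$ lies in the closed substack $\cP^a$. By Theorem \ref{thm:quiver}, the closure in $\cP^c_Z$ is its open part where (C2) holds. This condition can be stated without the algebra structure. It asks that $x$ be a closed point, and that $d_i$ be the differential of the orbit map of a vector with nontrivial closed $H_i$-orbit. Here $H_1=\Aut(x)$, $H_{i+1}$ is the stabilizer of that vector, and $\dim H_{k+1}=1$. The vector can be chosen in the $H_i$-span of the image of $d_i$, so only the tangent space of $[Z/G]$ is involved. Finally, the stable locus consists of the closed points with one-dimensional automorphism group.
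\end{proof}

Let $F$ be a polystable sheaf on $X$. For $a\in\End(F)$ and $x\in\Ext^1(F,F)$, put $\mu_a(x)=\omega([a,x],x)$. Up to a constant, these quadrics are the components of the Yoneda square. We use the following local structure theorem. There is a stack with a closed point and with strongly \'etale maps to
\[
 \fM\qquad\text{and}\qquad[\mu^{-1}(0)/\Aut(F)]
\]
which send this point to $F$ and to $0$. See \cite[\S5]{Dav21}; the underlying formality theorem for sheaves is due to \cite{BZ19,BMM21}.

We may assume that the induced identifications of automorphism groups and tangent spaces are the identity. Indeed, they match the quadratic equations of the two tangent cones, and on both sides these are spanned by the $\mu_a$. So they define an automorphism of the model, and we compose with its inverse.

\subsection{The strict transform of the moment map}\label{ssec:moment}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
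By Lemma \ref{lem:local} we may take $A_0=\End(F)$, $R=\Ext^1(F,F)$ with the trivial stability condition, and $Z=\mu^{-1}(0)$. It suffices to consider charts with $x_0=0$, so $A_1=A_0$.

\medskip
\textsf{Step 1.} The equations.
\medskip

Let $a\in A_l$ and $c\in A_m$. The invariance of $\omega$ and \eqref{eq:divisible} give
\begin{equation}\label{eq:moment}
 \mu_a(x)=\sigma_l^2\,\omega([a,y_l],y_l),\qquad
 \mu_{[a,c]}(x)=2\sigma_l\sigma_m\,\omega([a,y_l],[c,y_m]).
\end{equation}
Let $D_m=[A_m,A_1]$ be the $H_m$-moving part of $A_1$. For $m\ge l$ we have $A_l\cap D_m=[A_l,A_m]$. Choose a basis of $A_1$ adapted to both flags
\[
 A_1\supset\dots\supset A_{k+1}=\CC,\qquad A_1\supset D_1\supset\dots\supset D_{k+1}=0.
\]
Discard the scalar basis element, whose moment map is zero. For each remaining element $b$, let $l=l(b)$ be the largest index with $b\in A_l$. Let $m=m(b)$ be the largest index $m>l$ with $b\in D_m$, and put $m=l$ if there is none. By \eqref{eq:moment},
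\[
 \varepsilon_b=\sigma_l^{-1}\sigma_m^{-1}\mu_b(x)
\]
is a regular function on $U$. Let $U'\subset U$ be the zero scheme of all $\varepsilon_b$. Where no $s_i$ vanishes, $U'$ is the preimage of $Z$.

\medskip
\textsf{Step 2.} If $u\in U'$, then $U'\to\Aff^k$ is smooth at $u$.
\medskip

Restrict to $s_1=\dots=s_k=0$. If $m=l$, then $\varepsilon_b$ becomes $\omega([b,w_l],w_l)$. If $m>l$, write $b=\sum[a,c]$ with $a\in A_l$ and $c\in A_m$. Since $[c,w_l]=0$, the function $\varepsilon_b$ becomes
\[
 2\sum\omega([a,w_l],[c,w_m])=2\,\omega([b,w_l],w_m).
\]
If we group the equations by $m(b)$, the Jacobian matrix with respect to $w_1,\dots,w_k$ is block triangular. Its $m$-th diagonal block consists of the linear forms
\[
 2\,\omega([b,x_{l(b)}],\,\cdot\,)|_{W_m},\qquad m(b)=m.
\]
The form $\omega$ identifies $W_m^*$ with $R_{H_{m+1}}$. Taking coinvariants in \eqref{eq:injective}, we get an injection
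\[
 \bigoplus_{l\le m}A_l/(A_{l+1}+A_l\cap D_{m+1})\longrightarrow R_{H_{m+1}}.
\]
The elements $b$ with $m(b)=m$ are independent on the left side, because the basis is adapted to both flags. So the Jacobian matrix has full rank.

It follows that, near $u$, $U'$ is the closure of its open part where no $s_i$ vanishes. Closures commute with the smooth base change $G\times U\to\tR$, so $U'$ is the pull-back of the closure of $Z\cap R^s$. This proves the first assertion.

\medskip
\textsf{Step 3.} The points.
\medskip

Suppose that $f(u)$ lies in the closure. By \eqref{eq:moment}, the functions $\omega([a,y_l],y_l)$ and $\omega([a,y_l],[c,y_m])$ vanish on the preimage of $Z\cap R^s$ near $u$, and hence at $u$. Thus
\[
 \omega([a,x_l],x_l)=0,\qquad\omega([a,x_l],[c,x_m])=0\qquad(a\in A_l,\ c\in A_m).
\]
The kernel of $N_1\to N_{k+1}$ is $\sum[A_l,x_l]$, so these equations say that the complete sheaf is symplectic. Conversely, they imply that all $\varepsilon_b$ vanish at $u$. Then $f(u)$ lies in the closure by Step 2.
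\end{proof}

\section{Stable reduction via the Kempf--Ness theorem}\label{sec:langton}

In this section $X$ is arbitrary, $\fM=[Z/G]$ as in Section \ref{ssec:ACK}, and $B=\CC[[z]]$.

\begin{theo}\label{thm:langton}
Let $F\in\fM(B)$ have geometrically stable generic fiber. Then $\Spec B\to\fM$ lifts to $\fC$ if and only if $F$ is polystable to all orders. Every geometrically stable sheaf over $\CC((z))$ has such a model after adjoining a root of $z$. An isomorphism between the generic fibers of two such models extends to an isomorphism over $B$ after multiplication by a power of $z$.
\end{theo}

\begin{proof}
Let $x\in Z(B)$ correspond to $F$. Call a subrepresentation of $x\bmod z^m$ \emph{admissible} if the quotient is flat over $B/z^m$ and has the same slope. By the Rees construction, it gives a $\Gm$-equivariant family of semistable representations over $\Aff^1\times\Spec(B/z^m)$. This family lies in $Z$, since $Z$ is closed in $R^{ss}$. So it is an equivariant family of sheaves, and hence the Rees family of a subsheaf of $F/z^mF$. Thus admissible subrepresentations correspond to the exact sequences in the definition of polystability to all orders. Splittings correspond too, as $\Phi$ is fully faithful. We may therefore argue with $x$.

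\medskip
\textsf{Step 1.} If $x$ is polystable to all orders, then it lifts to $\tR$.
\medskip

The map $[\,\cdot\,,x]:A_0\otimes B\to R\otimes B$ has kernel $B\cdot1$. Let $0<m_1<\dots<m_k$ be the distinct positive exponents in its Smith normal form. Put $m_0=0$ and $s_i=z^{m_i-m_{i-1}}$. Let $\Gamma_{(i)}$ be the algebra of all solutions of $[\varphi,x]=z^{m_i}\psi$. As in Lemma \ref{lem:standard}, the normal form shows that $\Gamma_{(i)}$ is a subbundle. For $i\ge1$, its special fiber is the preimage of the graph of a nonzero map $d_i:A_i\to N_i$, where $A_{i+1}=\ker d_i$, $N_{i+1}=\coker d_i$ and $A_{k+1}=\CC$. The fiber is a subalgebra, so $d_i$ is a derivation. By Propositions \ref{prop:normalform} and \ref{prop:chart}, it is enough to show that $x(0)$ and all $d_i$ are polystable. For $x(0)$ this is the hypothesis with $m=1$.

By induction $A_i$ is semisimple, so $d_i=[\,\cdot\,,v]$ for some $v\in N_i$. We check \eqref{eq:criterion}. Let $e\in A_i$ be an idempotent with $(1-e)ve=0$. Choose a lift $\tilde v\in R$ of $v$ with $(1-e)\tilde ve=0$. Then $(e,[e,\tilde v])$ is an idempotent in the special fiber of $\Gamma_{(i)}$. Lift it to an idempotent $(\tilde e,\psi)\in\Gamma_{(i)}$. We have
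\[
 (1-\tilde e)x\tilde e=-z^{m_i}(1-\tilde e)\psi\tilde e\equiv0\pmod{z^{m_i+1}}.
\]
So the image of $\tilde e$ is a subrepresentation modulo $z^{m_i+1}$. It is admissible, because $e$ is an endomorphism of $x(0)$. By hypothesis it is the image of an idempotent commuting with $x$ modulo $z^{m_i+1}$. By the Smith normal form, the reduction $e'$ of this idempotent lies in $A_{i+1}$. It has the same image as $e$, so $e'A_i=eA_i$. Hence $d_i$ is polystable.

The resulting lift lies in the closed subscheme $\cP^c_Z$, because its generic point does.

\medskip
\textsf{Step 2.} Existence.
\medskip

Write a Kronecker module as a tuple of matrices $x_\alpha$. The stability condition is given by a real central element $\theta\in A_0$, and the image of an idempotent $e$ has the same slope as $x$ if and only if $\mathrm{tr}(\theta e)=0$. By King's form of the Kempf--Ness theorem \cite[\S6]{Kin94}, the polystable orbits are those containing a solution of
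\begin{equation}\label{eq:KN}
 \sum_\alpha[x_\alpha,x_\alpha^*]=\theta.
\end{equation}
The assertion that every stable orbit contains a solution is a first order statement about the real numbers. By the Tarski--Seidenberg principle it holds over the real closed field of real Puiseux series. So, after adjoining a root of $z$ and renaming it $z$, we may assume that $x\in R\otimes\CC((z))$ satisfies \eqref{eq:KN}. Complex conjugation acts on the coefficients.

Let $\|\cdot\|^2$ be the sum of the hermitian squares of all entries. Its order in $z$ is twice the minimal order of an entry. Taking the trace of \eqref{eq:KN} at one vertex shows that $\|x\|^2$ is constant, so $x\in R\otimes B$. The reduction $x(0)$ satisfies \eqref{eq:KN}, so it is polystable and $x\in Z(B)$.

Given an admissible subrepresentation modulo $z^m$, lift it to a graded direct summand over $B$. The orthogonal projection $e$ to this summand is defined over $B$, since its Gram matrix is invertible at $z=0$. Multiplying \eqref{eq:KN} by $e$ and taking the trace, we find
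\[
 \|ex(1-e)\|^2=\|(1-e)xe\|^2.
\]
As $(1-e)xe$ vanishes modulo $z^m$, so does $ex(1-e)$. Thus the image of $1-e$ is an invariant complement, and $x$ is polystable to all orders.

\medskip
\textsf{Step 3.} Uniqueness, and the converse of Step 1.
\medskip

Suppose that two points of $\tR(B)$ differ by $g\in G(\CC((z)))$. The action of $G/\Gm$ is proper, so the class of $g$ lies in $(G/\Gm)(B)$. This means that $z^cg\in G(B)$ for some $c$. Together with Step 1, this proves uniqueness.

Finally, suppose that $x$ lifts to $\tR$. By Steps 1 and 2 and the preceding paragraph, after adjoining a root of $z$ it becomes isomorphic to a model which is polystable to all orders. An exact sequence which splits after a faithfully flat base change is split. Hence $x$ is polystable to all orders.
\end{proof}

\end{document}
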